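\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Tightness of the maximum of two dimensional Ginzburg-Landau fields without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The centered maximum of a two-dimensional Ginzburg-Landau field is shown to be tight, with uniform exponential tails, for every finite even convex potential obeying a mild growth condition. No bound on the second derivative is needed, and the potentials $|x|^p$, $p\ge1$, are all covered.
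\end{abstract}

\section{Introduction}

Fix a function $V:\R\to[0,\infty)$, not identically zero, such that
\begin{gather}
V\text{ is convex},\qquad V(x)=V(-x),\qquad V(0)=0,\label{a1}\\
|V'(x)|\le C_V\,e^{V(x)/20}\quad\text{for a.e. }x,\label{a2}
\end{gather}
with some $C_V<\infty$. Since $V$ grows at least linearly, \eqref{a2} is automatic when $V$ has polynomial growth. It also holds for much faster growing potentials such as $\cosh x-1$. The potential may have corners and affine pieces, and it may vanish on an interval.

Let $D_N=[-N,N]^2\cap\Z^2$ and $D_N^\circ=(-N,N)^2\cap\Z^2$. The Ginzburg-Landau field with zero boundary condition is the random function $\phi:\Z^2\to\R$ that vanishes off $D_N^\circ$ and has law
\[
d\mu_N=Z_N^{-1}\exp\Big[-\sum_eV(\nabla\phi(e))\Big]\prod_{x\in D_N^\circ}d\phi(x),
\]
the sum running over nearest neighbor edges. We write $M_U=\max_{x\in U}\phi(x)$ and $M_N=M_{D_N}$.

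For quadratic $V$, tightness of $M_N-\E M_N$ was proved along a subsequence in \cite{BDeZ} and along the full sequence in \cite{BZ12}. Tail bounds followed in \cite{Di}, and convergence in law in \cite{BDZ}. The non-Gaussian results assume bounded elliptic contrast, that is, $V\in C^2$ and $0<c_-\le V''\le c_+<\infty$. Under this assumption Belius and Wu \cite{BW} found the leading order of $M_N$, and Wu and Zeitouni \cite{WZ} proved that $M_N-\E M_N$ is tight along a subsequence. When $V''$ is also Lipschitz, Schweiger, Wu and Zeitouni \cite{SWZ} obtained tightness along the full sequence, around the explicit centering $\sqrt g\,(2\log N-\frac34\log\log N)$. These three papers rest on the Brascamp-Lieb inequality and on Miller's harmonic coupling \cite{M}, both of which use ellipticity.

Without ellipticity, logarithmic lower bounds on the variance and on the maximum were proved in \cite{MP}, and logarithmic upper bounds on the variance in \cite{MaP,Da}, each for a class of potentials. As far as we know, tightness of the maximum was open for $V(x)=|x|$, $x^4$ and $x^2+x^4$, even along a subsequence. We remove both ellipticity bounds, and the passage to a subsequence, from the theorem of \cite{WZ}.

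\begin{theorem}\label{main}
Assume \eqref{a1} and \eqref{a2}. There are $c,C\in(0,\infty)$, depending only on $V$, such that for all $N\ge2$ and $y\ge0$,
\[
\mu_N\big(|M_N-\E M_N|\ge y\big)\le Ce^{-cy},\qquad c\log N\le\E M_N\le C\log N.
\]
In particular, $\{M_N-\E M_N\}_{N\ge2}$ is tight and $\sup_N\Var M_N<\infty$.
\end{theorem}

The upper tail decays only exponentially in the Gaussian case \cite{Di}, so the form of the bound cannot be improved. Unlike \cite{SWZ}, we do not compute $\E M_N$ explicitly. We also do not treat potentials that take the value $+\infty$, such as the hammock potential, for which Lemma \ref{W} below fails.

The proof uses no Gaussian approximation. We follow the averages of $\phi$ around a high point from coarse to fine scales, and stop when they first become atypically large. At that scale, log-concavity shows that lowering the peak by $s$ multiplies its probability by at least $ce^{cs}$. Before that scale, a second peak nearby is unlikely, so the gains from different locations can be added. The idea of deducing tightness from steepness of the right tail goes back to Bramson and Zeitouni \cite{BZ09}. Our main tool is Knothe's coupling \cite{Kn}, run in an adaptively chosen order as in disagreement percolation \cite{BM}. We also borrow decimation from \cite{BLL,CD}, and from Magazinov and Peled \cite{MaP} the idea of gaining in the Pr\'ekopa-Leindler inequality from a percolating set on which the energy is strictly convex.

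\section{Preliminaries}

We write $\mu=\mu_N$ and $n=\lfloor\log_2N\rfloor$. Constants $c,C$ depend only on $V$ and may change from line to line. Distances are in the $\ell^1$ norm, and $Q(x,\rho)=\{y\in\Z^2:|y-x|\le\rho\}$. For bounded $N$ the theorem follows from Lemma \ref{grad}, so we always take $N$ large.

Let $\LL$ be the set of sites with even coordinate sum, with edges between diagonal neighbors. It is a rotated square lattice, and we identify its faces with the odd sites. For a face $z$, $\osc_zf$ is the oscillation of $f$ over the four corners of $z$.

\subsection{Log-concavity and gradient tails}

We use two standard facts. First, by the Pr\'ekopa-Leindler inequality \cite{Pr}, all marginals of $\mu$ are log-concave, and
\begin{equation}\label{BM}
\mu\big((1-\lambda)A+\lambda A'\big)\ge\mu(A)^{1-\lambda}\mu(A')^\lambda,\qquad0<\lambda<1.
\end{equation}
Second, since $V$ is convex, the conditional law of the field in a finite set is stochastically increasing in the boundary values (see e.g.\ \cite{Sh}), and adding a constant to the boundary values adds it to the field. We refer to this as monotonicity.

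\begin{lemma}\label{grad}
For every finite set $F$ of edges of $\Z^2$ and $0\le\lambda<1$,
\[
\E_\mu\exp\Big[\lambda\sum_{e\in F}V(\nabla\phi(e))\Big]\le(1-\lambda)^{-|F|}.
\]
\end{lemma}

\begin{proof}
The vector $(\nabla\phi(e))_{e\in F}$ lives on a subspace of dimension at most $|F|$. There it has density $e^{-\sum V(y_e)}g(y)$, with $g$ even and log-concave. Hence $g(y)\le g((1-\lambda)y)$. Also $(1-\lambda)V(y_e)\ge V((1-\lambda)y_e)$. Insert both bounds in $\int e^{-(1-\lambda)\sum V(y_e)}g(y)\,dy$ and rescale $y$.
\end{proof}

Distinct odd sites have disjoint sets of incident edges, and $V(\frac12\osc_z\phi)\le\sum_{e\ni z}V(\nabla\phi(e))$. So for every finite set $F$ of faces,
\begin{equation}\label{peierls}
\E_\mu\exp\Big[c\sum_{z\in F}\osc_z\phi\Big]\le C^{|F|}.
\end{equation}
Moreover, if $\phi$ has law $\mu(\cdot|A)$ with $\mu(A)\ge e^{-h}$ and $h\ge1$, then
\begin{equation}\label{fourth}
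\sum_{z\in F}\E(\osc_z\phi)^4\le C(|F|+h^4).
\end{equation}
To see this, put $Z_t=\sum_{z\in F}(\osc_z\phi-t)_+$. Summing \eqref{peierls} over subsets of $F$ gives $\E_\mu e^{cZ_t}\le(1+Ce^{-ct})^{|F|}$, so $\E Z_t\le C(h+|F|e^{-ct})$ by Jensen's inequality. Also $\E Z_t\le C|F|e^{h-ct}$. The left side of \eqref{fourth} equals $12\int_0^\infty t^2\,\E Z_t\,dt$. Use the first bound for $t\le2h/c$ and the second for larger $t$.

\subsection{Decimation}

For $\xi\in\R^4$ set $W(\xi)=-\log\int\exp[-\sum_iV(s-\xi_i)]\,ds$. The marginal of $\mu$ on $\LL$ has density proportional to $e^{-H}$. Here $H$ is the sum of $W$ over the faces $z\in D_N^\circ$, plus convex terms $V(\phi(x))$ at sites $x$ adjacent to the boundary.

\begin{lemma}\label{W}
The function $W$ is $C^2$, and $W''(\xi)[v,v]=\sum_{i<j}c_{ij}(\xi)(v_i-v_j)^2$, where the $c_{ij}$ are continuous and
\[
0<c_{ij}(\xi)\le C\exp\big[\tfrac25V(\tfrac12\osc\xi)\big].
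\]
The same upper bound holds for $(\partial_iW)^2$. In particular, evaluated at any face, $c_{ij}$ and $\partial_iW$ are bounded in $L^2(\mu)$.
\end{lemma}

\begin{proof}
Give $s$ the density proportional to $e^{-\Phi(s)}$, where $\Phi(s)=\sum_iV(s-\xi_i)$, and put $V_i'=V'(s-\xi_i)$. By \eqref{a2} we may differentiate once in each of two distinct variables. This gives $\partial_iW=-\E V_i'$ and $-\partial_j\partial_iW=\Cov(V_i',V_j')=:c_{ij}$, which is continuous in $\xi$. Invariance of $W$ under adding constants supplies the derivatives $\partial_i^2W$ and the formula for $W''$. The covariance is positive because $V_i',V_j'$ are nonconstant nondecreasing functions of $s$, and $s$ has full support.

Dilating about the minimizer of $\Phi$, as in Lemma \ref{grad}, gives $\E(V_i')^2\le C\E e^{\Phi/10}\le Ce^{\min\Phi/10}$. Finally $\min\Phi\le4V(\frac12\osc\xi)$. The $L^2$ bounds follow from Lemma \ref{grad} with $\lambda=4/5$.
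\end{proof}

\subsection{Quantile couplings}

Consider finitely many laws for fields on $\LL$, each having a density on a finite set of sites and vanishing elsewhere. Sites where all fields vanish count as revealed from the start. We reveal the others one at a time, choosing the next site as a function of the history. To reveal $x$, draw a fresh uniform variable $\omega\in(0,1)$. Give each field the $\omega$-quantile of its law at $x$, conditioned on its own revealed values. We call the result a \emph{quantile coupling}.

A \emph{stopping set} is the set $S$ of sites revealed at a stopping time. Given the history up to that time, each field has its own law conditioned on its values on $S$. For $f\ge0$, we write $f_S$ for the integral of $f$ over the unrevealed coordinates.

\begin{lemma}\label{super}
Let $\phi,\psi$ be fields in a quantile coupling, with densities $p,q$ on the same set of sites. For every stopping set $S$, every $\lambda\in[0,1]$ and every Borel function $f\ge0$,
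\[
\E\,\frac{f_S\big((1-\lambda)\phi+\lambda\psi\big)}{p_S(\phi)^{1-\lambda}\,q_S(\psi)^\lambda}\le\int f.
\]
\end{lemma}

\begin{proof}
We check that the ratio is a supermartingale. Let $\pi_1,\pi_2$ be the conditional densities at the next site $x$, and $a_1,a_2$ their quantile functions. Then $a_i'=1/\pi_i(a_i)$ a.e. The increasing function $a=(1-\lambda)a_1+\lambda a_2$ therefore satisfies $a'\ge\pi_1(a_1)^{\lambda-1}\pi_2(a_2)^{-\lambda}$. Now use $\int_0^1g(a)a'\,d\omega\le\int g$, where $g$ is $f_{S\cup\{x\}}$ as a function of the coordinate $x$.
\end{proof}

\subsection{Good faces}\label{good}

Each of our couplings contains one or two \emph{reference fields}. Their laws are the marginals on $\LL$ of translates of $\mu$ by vectors of $\LL$. A face $z$ is \emph{good} if each reference field has oscillation at most $L$ on every face that meets $z$, and \emph{bad} otherwise. By \eqref{peierls}, a set $F$ of faces is entirely bad with probability at most $p_L^{|F|}$, where $p_L\to0$ as $L\to\infty$. We fix $L$ so large that, by counting connected sets, the sizes of bad clusters have exponential tails. If $w$ is the difference of two fields in the coupling, put
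\[
\En_z(w)=\E\big[1_{\{z\text{ good}\}}\min(\osc_zw,1)^2\big].
\]

\begin{lemma}\label{energy}
Let $\psi\sim\mu$ be a reference field, and let $\phi\sim\mu(\cdot|A)$ with $\mu(A)\ge e^{-h}$. In any quantile coupling, $\sum_z\En_z(\phi-\psi)\le Ch$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{super} with all sites revealed, $\lambda=1/2$ and $f=q$. Since $p\le e^hq$, we get $\E e^\Delta\le e^{h/2}$, where $\Delta=\frac12H(\phi)+\frac12H(\psi)-H(\frac{\phi+\psi}2)$. Hence $\E\Delta\le h/2$.

Every term of $H$ contributes a nonnegative amount to $\Delta$. With $w=\phi-\psi$, a face $z\in D_N^\circ$ contributes $\frac12\int_0^1\min(t,1-t)W''(\psi+tw)[w,w]\,dt$. If $\osc_z\psi\le L$, restrict the integral to $t\le\frac12\min(1,1/\osc_zw)$. By Lemma \ref{W} and compactness, the contribution is at least $c\min(\osc_zw,1)^2$.

A face $z\notin D_N^\circ$ has at most one corner $x\in D_N^\circ$. Such an $x$ is also a corner of a face $z'\in D_N^\circ$ with a corner on the boundary. Thus $\osc_zw\le\osc_{z'}w$, and we charge $z$ to $z'$.
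\end{proof}

We have no energy bound on bad faces, so we go around them. Regard faces as closed squares. A \emph{hull} is a connected component of the union of the bad faces, with its holes filled in, that is maximal under inclusion. Hulls are disjoint. The boundary of a hull is connected and consists of edges of good faces. Choose one boundary vertex of each hull. Let $\hat x$ be this vertex if $x$ lies in the hull, and $\hat x=x$ if $x$ lies in no hull. Let $m_x$ be $4$ plus the largest diameter of a hull containing $x$ or a neighbor of $x$, so that $\PP(m_x>m)\le Ce^{-cm}$. Define
\[
\tilde w(x)=w(\hat x),\qquad G_x=\sum_{\substack{|z-x|\le m_x\\z\text{ good}}}\osc_zw,\qquad G^*_x=\sum_{|z-x|\le m_x}\osc_zw.
\]
For neighbors $x,y\in\LL$, either $\hat x=\hat y$, or the edge $xy$ and the hull boundaries provide a path from $\hat x$ to $\hat y$ along good faces. This path stays within distance $m_x$ of $x$, and $w$ oscillates by at most $G_x$ on it. We call it the \emph{detour} of $xy$. In particular,
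\[
|\tilde w(x)-\tilde w(y)|\le G_x,\qquad|w(x)-\tilde w(x)|\le G_x^*.
\]
With $b_z=(\E(1+\osc_zw)^4)^{1/4}$, H\"older's inequality gives
\begin{equation}\label{G}
\E G_x\le C\sum_ze^{-c|z-x|}\,b_z\,\En_z(w)^{1/2},\qquad\E G_x^*\le C\sum_ze^{-c|z-x|}\,b_z.
\end{equation}
If both fields are conditioned on events of probability at least $e^{-\sqrt r}$, then \eqref{fourth} gives
\begin{equation}\label{b}
\sum_{z\in Q(x,\rho)}b_z^2\le C\rho^2\qquad\text{for all }x\text{ and all }\rho\ge r\ge1.
\end{equation}

\subsection{Tail bound for averages}

An \emph{average at scale $r$ around $x\in\LL$} is a probability measure on $\LL\cap Q(x,C_0r)$ with all masses at most $C_0r^{-2}$. Here $C_0$ is a large absolute constant.

\begin{lemma}\label{avg}
Let $\alpha,\alpha'$ be averages at scales $1\le r\le r'$ around $x$, and let $\ell(\phi)=\alpha(\phi)-\alpha'(\phi)$. For all $h\ge1$,
\[
\mu\Big(|\ell|>C\sqrt{1+\log(r'/r)}\,\big(\sqrt h+hr^{-1/4}\big)\Big)\le e^{-h}.
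\]
\end{lemma}

\begin{proof}
We may assume that $\ell$ is not a.s.\ zero. Define $t(h)$ by $\mu(\ell\ge t(h))=e^{-h}$. Suppose first that $h\le\sqrt r$. Couple $\phi\sim\mu(\cdot|\ell\ge t(h))$ with $\psi\sim\mu$, and put $w=\phi-\psi$. Since $\E\ell(\psi)=0$, we have $t(h)\le\E\ell(w)$. By \eqref{G} and \eqref{b}, $\E|\ell(w-\tilde w)|\le C$.

The $\ell^1$ Poincar\'e inequality on the squares $\LL\cap Q(x,2^jC_0r)$ gives
\[
|\ell(\tilde w)|\le C\sum_{|y-x|\le Cr'}\frac{G_y}{r+|y-x|}.
\]
Now apply \eqref{G}, the Cauchy-Schwarz inequality, \eqref{b} on each dyadic annulus, and Lemma \ref{energy}. The right side has mean at most $C\sqrt{h(1+\log(r'/r))}$.

For $h>\sqrt r$, concavity of $t\mapsto\log\mu(\ell\ge t)$ gives $t(h)\le Ch\,t(\sqrt r)/\sqrt r$. The lower tail follows by symmetry.
\end{proof}

Taking $\alpha'$ supported outside $D_N$, with $r'$ of the order of $r$ plus the distance to the boundary, bounds $\alpha(\phi)$ itself. Let $A_\rho\phi(x)$ be the mean of $\phi$ over $\LL\cap Q(x,\rho)$. Apply Lemma \ref{avg} between consecutive dyadic scales up to $n^4$, and once more between $n^4$ and $N$. Together with Lemma \ref{grad} and a union bound, this yields a constant $C_1\ge1$ with
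\begin{equation}\label{crude}
\mu\big(\max|\phi|>C_1h\big)\le e^{-h},\qquad h\ge n.
\end{equation}

\section{The recursion and proof of Theorem \ref{main}}

We derive a recursion in $t$ for the probability that the maximum over a box exceeds $t$. Let $t_*$ be the smallest $t$ with $\mu(M_N\le t)\ge1/4$. Put $r_k=2^{n-k}$, and let $k_*$ be the largest $k$ with $r_k\ge n^3$.

A \emph{box of level} $k\le k_*$ is a set $B=(a+[0,r_k)^2)\cap\Z^2$ with corner $a\in r_k\Z^2$. Write $Q_B(\sigma)=Q(a,\sigma r_k)$. The box is \emph{interior} if $Q_B(12)\subset D_N^\circ$; its sub-boxes are then interior too. Two boxes of the same level are \emph{separated} if their sets $Q_B(11)$ are disjoint. Let $\bar\phi_B$ be the mean of $\phi$ over $\LL\cap Q_B(10)\setminus Q_B(9)$, and put
\[
Y_B=M_B-\bar\phi_B.
\]
For every box $B'\supseteq B$, the average $\bar\phi_{B'}$ depends only on sites outside $Q_B(9)$. By Lemma \ref{avg}, an interior box of level $k$ satisfies
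\begin{equation}\label{env}
\mu\big(|\bar\phi_B|>C\sqrt{kh}\big)\le e^{-h},\qquad1\le h\le30n.
\end{equation}

The first two lemmas say that the height $t_*$ is rarely reached from a low average, or close to the boundary.

\begin{lemma}\label{A}
We have $t_*\ge c\log N$. There is $\eps\in(0,1)$, depending only on $V$, such that if $B,B'$ are separated interior boxes of level $k\le k_*$, then
\[
\mu(Y_B>t_*-4\eps k)\le C4^{-0.8k},\qquad\mu\big(\min(Y_B,Y_{B'})>t_*-4\eps k\big)\le C4^{-1.6k}.
\]
The first bound holds for every interior box $B$ of level $k$.
\end{lemma}

\begin{lemma}\label{thin}
Let $T$ be the set of sites of $D_N$ within distance $n^4$ of the boundary. Then $\mu(M_T>t_*)\le CN^{-c}$.
\end{lemma}

Let $k_0\le n/2$ exceed a large constant, and fix an interior box $B_0$ of level $k_0$. Define $k_{i+1}=\min(\lceil(1+\gamma)k_i\rceil,k_*)$, stopping at $k_I=k_*$. By Lemma \ref{avg}, we can fix $\gamma=\gamma(V)>0$ so small that the following holds. If $k_i<j\le k_{i+1}$, if $P,P'$ are boxes of level $j$ with corners within distance $104r_j$, and if $\hat P\supset P$ has level $k_i$, then
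\begin{equation}\label{incr}
\mu\big(\bar\phi_{P'}-\bar\phi_{\hat P}>\eps j\big)\le e^{-10j}.
\end{equation}

For a box $B\subset B_0$ of level at least $k_j$, write $e_j(B)=\bar\phi_{B'}$, where $B'\supseteq B$ has level $k_j$. Take thresholds $\theta_j\in[\eps k_j,2\eps k_j]$. For $B\subset B_0$ of level $k_i$, put
\[
A_B(t,s)=\{M_B>t\}\cap\{e_j(B)\le\theta_j+s\text{ for all }j<i\}\cap\{e_i(B)>\theta_i-s\},
\]
omitting the last condition when $i=I$. The third lemma gives the gain from lowering a peak.

\begin{lemma}\label{B}
For $t\ge t_*$ and $0<s\le\eps k_0$,
\[
\mu\big(A_B(t+s,0)\big)\le Ce^{-cs}\mu\big(A_B(t,s)\big)+e^{-10k_i}.
\]
\end{lemma}

These three lemmas are proved in Section \ref{proofs}. We first deduce the recursion and the theorem.

\begin{lemma}\label{rec}
There is a constant $s=s(V)$ such that $u(t)=\mu(M_{B_0}>t)$ satisfies
\[
u(t+s)\le\tfrac12u(t)+C4^{-1.6k_0},\qquad t\ge t_*.
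\]
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the set of boxes $B\subset B_0$, of levels $k_0,\dots,k_I$, for which $A_B(t,s)$ occurs. Follow the boxes containing a maximizer of $\phi$ in $B_0$ until a threshold is first exceeded or level $k_I$ is reached. This shows that $\{M_{B_0}>t+s\}\subset\bigcup_BA_B(t+s,0)$. Lemma \ref{B} then gives, for every choice of thresholds,
\begin{equation}\label{first}
u(t+s)\le Ce^{-cs}\,\E|\mathcal Z|+Ce^{-10k_0}.
\end{equation}

We take the $\theta_j$ independent and uniform in their intervals, and bound the mean of $|\mathcal Z|$. Let $\mathcal T$ consist of the boxes $B\subset B_0$, of any level $k\le k_*$, such that $M_B>t$ and $e_j(B)\le3\eps k_j$ whenever $k_j<k$. This is a tree under inclusion, possibly empty. It contains $\mathcal Z$ and does not depend on the thresholds. On a branch of $\mathcal T$, every element of $\mathcal Z$ except the smallest satisfies $|e_i-\theta_i|\le s$ at its own level $k_i$. Averaging over the thresholds, a branch therefore contains at most $1+\sum_i2s/(\eps k_i)\le2$ elements of $\mathcal Z$, provided $k_0$ is large in terms of $s$. It remains to count the leaves of $\mathcal T$.

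The leaves are disjoint dyadic squares. Repeatedly select a smallest remaining leaf, of side $r$ say, and discard the other remaining leaves within distance $200r$ of it. Each step discards boundedly many leaves. In each selected leaf choose a point where $\phi>t$.

Suppose there are at least two chosen points. Given one of them, $x$, let $x'$ be a nearest other one, and define $j$ by $50r_j\le|x-x'|<100r_j$. Let $P\ni x$ and $P'\ni x'$ have level $j$. Then $j>k_0$, and by the selection rule the smaller of the two leaves has level greater than $j$. Hence:
\begin{itemize}
\item $P,P'\subset B_0$ have level $j\in(k_0,k_*]$, and the distance between their corners lies in $[46r_j,104r_j]$;
\item $M_P>t$ and $M_{P'}>t$, and at least one of $P,P'$ belongs to $\mathcal T$.
\end{itemize}
The map $x\mapsto P$ is injective, since $P$ contains no other chosen point. Thus $\mathcal T$ has at most $C(1_{\{M_{B_0}>t\}}+\mathcal N)$ leaves, where $\mathcal N$ counts the pairs $(P,P')$ with these two properties.

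For such a pair, \eqref{incr} shows that $\bar\phi_P,\bar\phi_{P'}\le4\eps j$, apart from an event of probability $2e^{-10j}$. By Lemma \ref{A},
\[
\E\mathcal N\le C\sum_{j>k_0}4^{j-k_0}4^{-1.6j}\le C4^{-1.6k_0}.
\]
So $\E|\mathcal Z|\le Cu(t)+C4^{-1.6k_0}$, with $C$ independent of $s$. Insert this in \eqref{first} and choose $s$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Iterating Lemma \ref{rec} $4k_0$ times gives
\[
\mu(M_{B_0}>t_*+4sk_0)\le C4^{-1.6k_0}.
\]
There are at most $C4^{k_0}$ interior boxes of level $k_0$. Every other site of $D_N$ lies in $T$ or in a maximal interior box of some level $j\in(k_0,k_*]$. A maximal box $B$ of level $j$ is within distance $Cr_j$ of the boundary, so there are at most $C2^j$ of them, and Lemma \ref{avg} gives $\mu(\bar\phi_B>\eps j)\le e^{-10j}$. By Lemmas \ref{A} and \ref{thin},
\[
\mu(M_N>t_*+4sk_0)\le C4^{-0.6k_0}+C\sum_{j>k_0}2^j4^{-0.8j}+CN^{-c}\le Ce^{-ck_0}
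\]
for $C\le k_0\le n/2$. After decreasing $c$, this gives $\mu(M_N>t_*+y)\le Ce^{-cy}$ for $0\le y\le C_1n$. For larger $y$ the same bound follows from \eqref{crude}.

By \eqref{BM}, the function $t\mapsto\mu(M_N\le t)$ is log-concave. It equals $1/4$ at $t_*$, because $M_N$ has no positive atoms, and it is at least $1/2$ at $t_*+C$. Hence $\mu(M_N\le t_*-y)\le2^{-y/C}$. The two tail bounds give $|\E M_N-t_*|\le C$. Finally, $c\log N\le t_*\le C\log N$ by Lemma \ref{A} and \eqref{crude}.
\end{proof}

\section{Proof of Lemmas \ref{A}, \ref{thin} and \ref{B}}\label{proofs}

We begin with a coupling. Fix a box $B$ with corner $a$ and side $r\ge n^3$. Let $\mu_1,\mu_2$ be translates of $\mu$ by vectors of $\LL$, such that $B$ is interior for both domains. Let $\psi^1\sim\mu_1$ and $\psi^2\sim\mu_2$ be the reference fields. These two laws may be mutually singular, and the following Caccioppoli estimate takes the place of Lemma \ref{energy}.

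\begin{lemma}\label{cacc}
In any quantile coupling that reveals the sites outside $Q_B(9)$ first,
\[
\sum_{z\in Q_B(7)}\En_z(\psi^1-\psi^2)\le C.
\]
\end{lemma}

\begin{proof}
Put $w=\psi^1-\psi^2$ and $v=w-\bar w_B$. For $x\in\LL\cap Q_B(8)$, the function $\partial_xH$ is the same for both fields. We claim that
\begin{equation}\label{ibp}
\E\big[v(x)\big(\partial_xH(\psi^1)-\partial_xH(\psi^2)\big)\big]\le0.
\end{equation}
Condition on the history just before $x$ is revealed; it determines $\bar w_B$. Let $\pi_i,a_i$ be the conditional density and quantile function of $\psi^i(x)$, and put $\kappa_i=\pi_i\circ a_i$, so that $a_i'=1/\kappa_i$. Given also the uniform variable $\omega$ at $x$, the mean of $\partial_xH(\psi^i)$ is $-(\log\pi_i)'(a_i(\omega))=-\kappa_i'(\omega)$. So the conditional expectation in \eqref{ibp} equals
\[
\int_0^1(a_1-a_2-\bar w_B)(\kappa_2'-\kappa_1')\,d\omega=-\int_0^1\frac{(\kappa_2-\kappa_1)^2}{\kappa_1\kappa_2}\,d\omega\le0.
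\]
There are no boundary terms. Indeed, $\kappa_i'\in L^2$ by Lemma \ref{W}, so $\kappa_i=O(\sqrt\omega)$ at $0$, while $a_i=O(\log(1/\omega))$ by log-concavity. The same applies at $1$.

Put $f(\sigma)=1+\sum_{z\in Q_B(\sigma)}\En_z(w)$. Let $7\le\sigma<\sigma+\delta\le8$ with $\delta\ge r^{-1/2}$. Take a $C/(\delta r)$-Lipschitz cutoff $\eta$, equal to $1$ on $Q_B(\sigma+\delta/8)$ and to $0$ off $Q_B(\sigma+\delta/4)$. Multiply \eqref{ibp} by $\eta(x)^2$ and sum over $x$. On each face write $\bar c_{ij}=\int_0^1c_{ij}(\psi^2+tw)\,dt$, with $i,j$ labelling the corners. We obtain
\[
\E\sum_z\sum_{i<j}\bar c_{ij}(\eta_iv_i-\eta_jv_j)^2\le\E\sum_z\sum_{i<j}\bar c_{ij}(\eta_i-\eta_j)^2v_iv_j.
\]
On good faces $\bar c_{ij}\ge c$. Since $\osc$ is convex, Lemmas \ref{grad} and \ref{W} give $\E\bar c_{ij}^{\,2}\le C$. Therefore
\begin{equation}\label{cac1}
f(\sigma)\le1+C\delta^{-2}\|v\|_4^2,\qquad\text{where }\|g\|_p^p=r^{-2}\sum_{x\in\LL\cap Q_B(\sigma+\delta/2)}\E|g(x)|^p.
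\end{equation}

Put $\rho_j=2^{-j}\delta r/4$ and $d_j=(A_{\rho_{j+1}}-A_{\rho_j})\tilde w$. Since $A_\rho$ is the identity on $\LL$ for $\rho<2$,
\[
v=(A_{\rho_0}w-\bar w_B)+(w-\tilde w)-A_{\rho_0}(w-\tilde w)+\sum_{j\ge0}d_j.
\]
By Lemma \ref{avg}, applied to each field, the first term has $\|\cdot\|_4$ norm at most $C\sqrt{\log(2/\delta)}$. By \eqref{peierls}, $\E(G_x^*)^8\le C$. So the next two terms have bounded norm, and Lemma \ref{avg} gives $\|d_j\|_8\le C$.

The Poincar\'e inequality gives $|d_j(x)|\le C\rho_j^{-1}\sum_{y\in Q(x,\rho_j)}G_y$. Apply \eqref{G}, where now $b_z\le C$. The faces outside $Q_B(\sigma+\delta)$ contribute a negligible amount, because $\delta r\ge\sqrt r$. We get $\|d_j\|_1\le C2^{-j}f(\sigma+\delta)^{1/2}$. By interpolation, $\|d_j\|_4\le C2^{-j/7}f(\sigma+\delta)^{1/14}$. Hence \eqref{cac1} becomes
\[
f(\sigma)\le C\delta^{-3}f(\sigma+\delta)^{1/7}.
\]
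Iterate from $\sigma=7$ with $\delta=1/2,1/4,\dots$, as long as $\delta\ge r^{-1/2}$, and finish with the trivial bound $f(8)\le Cr^2$. This gives $f(7)\le C$.
\end{proof}

For a stopping set $S$, let $\partial S$ be the set of sites of $S$ that share a face with an unrevealed site.

\begin{lemma}\label{explore}
There is a constant $C_*$ with the following property. Let $1\le h\le\sqrt r$, and let $\phi^i\sim\mu_i(\cdot|A_i)$ with $\mu_i(A_i)\ge e^{-h}$, $i=1,2$. There are a quantile coupling and a stopping set $S$, containing $\LL\setminus Q_B(6)$ and disjoint from $Q_B(3)$, such that $w=\phi^1-\phi^2$ satisfies
\begin{equation}\label{success}
w\le\bar w_B+C_*\sqrt h\quad\text{on }\partial S
\end{equation}
with probability at least $0.9$.
\end{lemma}

\begin{proof}
Consider any quantile coupling of $\phi^1,\phi^2,\psi^1,\psi^2$ that reveals the sites outside $Q_B(9)$ first. Lemmas \ref{energy} and \ref{cacc} give $\sum_{z\in Q_B(7)}\En_z(w)\le Ch$. Let $\alpha$ be the uniform measure on $\LL\cap Q_B(5)$, and put $\Sigma=r^{-1}\sum_{x\in\LL\cap Q_B(5)}G_x$. By \eqref{G}, \eqref{b} and Lemma \ref{avg},
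\[
\E\Sigma+\E|\alpha(\tilde w)-\bar w_B|\le C\sqrt h.
\]
By the Poincar\'e inequality and averaging over even $\rho\in[4r,5r]$, some cycle $\Gamma=\{x:|x-a|=\rho\}$ of $\LL$ satisfies
\[
\sum_{x\in\Gamma}\big(G_x+r^{-1}|\tilde w(x)-\alpha(\tilde w)|\big)\le C\Sigma.
\]
Concatenating the detours of its edges gives a closed path on which $|w-\alpha(\tilde w)|\le C\Sigma$. With probability at least $1-Cr^2e^{-cr}$, we have $m_x<r/2$ throughout $Q_B(5)$. The path then lies in $Q_B(6)\setminus Q_B(3)$ and surrounds $Q_B(3)$. By Markov's inequality there is thus a constant $C_*$, \emph{independent of the order of revealing}, such that with probability at least $0.9$ some such closed path has $w\le\bar w_B+C_*\sqrt h$ at all its vertices.

Now we choose the order. Call a site \emph{high} if $w>\bar w_B+C_*\sqrt h$ there. Reveal the sites outside $Q_B(9)$, then those outside $Q_B(6)$. Afterwards, as long as an unrevealed site outside $Q_B(3)$ shares a face with a revealed high site, reveal one such site. Let $S$ be the set revealed when this stops, and then reveal the remaining sites in a fixed order. A chain of high sites, consecutive ones sharing a face, cannot cross the closed path found above. So when that path exists, no high site of $S$ shares a face with a site of $Q_B(3)$, and $\partial S$ contains no high site.
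\end{proof}

The coupling succeeds only with constant probability. This is enough to compare rare events, because we may condition on them before coupling.

\begin{lemma}\label{compare}
Let $E_1,E_2$ depend only on sites outside $Q_B(9)$, and let $1\le h\le\sqrt r$. If $\mu_1(E_1\cap\{Y_B>t\})\ge e^{-h}$ and $\mu_2(E_2)\ge e^{-h}$, then
\[
\mu_2\big(Y_B>t-C_*\sqrt h\,\big|\,E_2\big)\ge\tfrac12\,\mu_1(Y_B>t\,|\,E_1).
\]
\end{lemma}

\begin{proof}
Use Lemma \ref{explore} with $A_1=E_1\cap\{Y_B>t\}$ and $A_2=E_2$. Put
\[
q_1=\mu_1(Y_B>t\,|\,\phi^1_S),\qquad q_2=\mu_2(Y_B>t-C_*\sqrt h\,|\,\phi^2_S).
\]
Under $\mu_i$, given the values on $S$, the variable $Y_B$ is independent of $E_i$. Hence $\E q_2$ is the left side of the claim. Lemma \ref{super}, with $\lambda=0$ and $f$ the density of $\mu_1(\cdot|E_1)$ on $\LL$, gives $\E[1/q_1]\le1/\mu_1(Y_B>t|E_1)$. On the event \eqref{success}, monotonicity gives $q_2\ge q_1$. By the Cauchy-Schwarz inequality, $0.9^2\le\E[q_2]\,\E[1/q_1]$.
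\end{proof}

\begin{proof}[Proof of Lemma \ref{A}]
For $4\le k\le k_*$, let $B^k$ be the box of level $k$ with corner $0$; it is interior. Put $U_k(t)=\mu(Y_{B^k}>t)$, and choose $\tau_k$ with $U_k(\tau_k)=1/5$. By symmetry $U_k(0)\ge1/2$, so $\tau_k\ge0$.

Let $B_1,\dots,B_m$ be pairwise separated interior boxes of level $k$, and let $\mathcal F$ be generated by the field outside $\bigcup_iQ_{B_i}(9)$. The $Y_{B_i}$ are independent given $\mathcal F$. If $U_k(t)\ge e^{-h}$ and $1\le h\le10n$, then with probability at least $1-me^{-h}$,
\begin{equation}\label{trials}
\mu\big(Y_{B_i}>t-C_*\sqrt h\,\big|\,\mathcal F\big)\ge\tfrac12U_k(t)\quad\text{for all }i.
\end{equation}
Indeed, if this failed for some $i$ on an event $E_2$ of probability at least $e^{-h}$, then translating $B_i$ onto $B^k$ would contradict Lemma \ref{compare}.

\emph{Step 1: $\tau_k$ decreases linearly.} The box $B^k$ contains $50$ separated boxes of level $k+8$. Apply \eqref{trials} to them with $h=10$, and use Lemma \ref{avg} to compare their averages with $\bar\phi_{B^k}$. This gives
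\begin{equation}\label{boost}
\mu(Y_{B^k}>\tau_{k+8}-C)\ge0.98,\qquad4\le k\le k_*-8.
\end{equation}
With $k=4$, \eqref{boost} and \eqref{env} yield $\tau_{12}\le t_*+C$.

Let $\ell=\bar\phi_{B^{k+J}}-\bar\phi_{B^k}$, with $J$ large. Take a logarithmic cutoff $\zeta$ on $\LL$, equal to $1$ on $Q(0,10r_{k+J})$ and to $0$ off $Q(0,9r_k)$, with $\sum_z(\osc_z\zeta)^2\le C/J$. As in \cite{BLL}, integration by parts gives $\E[\ell\,(\zeta\cdot\nabla H)]=1$ and $\E(\zeta\cdot\nabla H)^2=\E H''[\zeta,\zeta]$. The latter is at most $C/J$ by Lemma \ref{W}. Thus $\Var\ell\ge cJ$. Since $\ell$ is symmetric and log-concave, $\mu(\ell>c\sqrt J)\ge1/4$.

Now $Y_{B^k}\ge Y_{B^{k+J}}+\ell$ and $1/4-0.02>1/5$. For a large constant $J$, \eqref{boost} therefore gives $\tau_k\ge\tau_{k+J'}+1$, where $J'=J+8$. Hence
\begin{equation}\label{linear}
\tau_{12+iJ'}\le t_*+C-i\qquad\text{whenever }12+iJ'\le k_*.
\end{equation}
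Since $\tau_k\ge0$, this proves $t_*\ge c\log N$.

\emph{Step 2: the tail of $Y_B$.} The remaining claims are trivial for bounded $k$, so let $k$ be large. Let $k'$ be the largest number of the form $12+iJ'$ not exceeding $k/10$. The box $B^{k'}$ contains between $c4^{0.9k}$ and $4^k$ pairwise separated boxes $B_i$ of level $k$. By Lemma \ref{avg} and Markov's inequality, with probability at least $0.9$, at least half of them satisfy $\bar\phi_{B_i}\ge\bar\phi_{B^{k'}}-C\sqrt k$. These conditions are $\mathcal F$-measurable.

Suppose $U_k(t)\ge4^{-0.8k}$. Then \eqref{trials} with $h=10k$, and conditional independence, give $\mu(Y_{B^{k'}}>t-C\sqrt k)>1/2$. By \eqref{linear},
\[
t\le\tau_{k'}+C\sqrt k\le t_*-k/(20J').
\]
With $\eps=1/(200J')$, we conclude that $U_k(t_*-5\eps k)<4^{-0.8k}$.

Apply Lemma \ref{compare} once more with $h=10k$. For every event $E$ depending only on sites outside $Q_B(9)$,
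\[
\mu\big(E\cap\{Y_B>t_*-4\eps k\}\big)\le2\cdot4^{-0.8k}\mu(E)+e^{-10k}.
\]
Take first the sure event, and then $E=\{Y_{B'}>t_*-4\eps k\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{thin}]
Let $\beta_\infty=\lim_{x\to\infty}V(x)/x\in(0,\infty]$. We claim that there is a finite constant $\beta\in(0,\beta_\infty]$ with
\[
t_*\ge0.45\,\beta^{-1}\log N.
\]
If $\beta_\infty=\infty$, this follows from Lemma \ref{A}. Otherwise take $\beta=\beta_\infty$, so that $V(x)\le\beta|x|$. By Lemma \ref{avg}, $\Var\phi(x)\le C\log N$ on $\LL$. So with probability tending to one, at least half of the odd sites of $D_N^\circ$ have $|\phi|\le(\log N)^{2/3}$ at all four neighbors. Given the field on $\LL$, each such site independently exceeds $0.45\,\beta^{-1}\log N$ with probability at least $N^{-1.8-o(1)}$. The claim follows.

For $x\in T$, apply Lemma \ref{avg} with $h=10\log N$ between consecutive dyadic scales from $\rho$ to $n^4$, and then to an average outside $D_N$. With probability at least $1-N^{-9}$,
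\[
|A_\rho\phi(x)|\le C\big(\sqrt h\log n+h\rho^{-1/4}\big).
\]
Fix $\rho=\rho(V)$ so that the right side is at most $0.05\,\beta^{-1}\log N$. Every $y\in Q(x,\rho)\setminus\{x\}$ is joined to $x$ by four edge-disjoint paths of bounded length. Lemma \ref{grad} therefore gives $\mu(\phi(x)-A_\rho\phi(x)>t)\le Ce^{-3\beta t}$. Hence $\mu(\phi(x)>t_*)\le CN^{-1.2}$, while $|T|\le CNn^4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{B}]
Write $k=k_i$, $A=A_B(t+s,0)$ and $A^+=A_B(t,s)$. We may assume $\mu(A)>e^{-10k}$.

\emph{The case $i<I$.} Use Lemma \ref{explore} with $h=10k$ to couple $\phi\sim\mu(\cdot|A)$ and $\psi\sim\mu$, and put $w=\phi-\psi$. By \eqref{env} with $20k$ in place of $h$, with probability at least $0.9$ all the averages $e_j(B)$, $j\le i$, are bounded in absolute value by $Ck$ for both fields. So there are a constant $C_2\ge1$ and an event $\mathcal G$ of probability at least $0.8$ on which $w\le C_2k$ on $\partial S$, and each $e_j(B)$ differs by at most $C_2k$ between the two fields.

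Put $\lambda=s/(C_2k)$ and $\chi=\phi-\lambda w$. On $\mathcal G$, the field $\chi$ satisfies the conditions on averages in $A^+$, and $\chi\ge\phi-s$ on $\partial S$. By monotonicity,
\[
\mu(A^+|\chi_S)\ge\mu(A|\phi_S)\quad\text{on }\mathcal G.
\]
Let $p,q$ be the densities of $\phi,\psi$ on $\LL$, and put
\[
\Lambda=p_S(\phi)/q_S(\phi)=\mu(A|\phi_S)/\mu(A).
\]
Apply Lemma \ref{super} to $f=q\,\mu(A^+|\,\cdot\,)$, where the conditioning is on the field on $\LL$. Since $q_S$ is log-concave, $q_S(\chi)\ge q_S(\phi)^{1-\lambda}q_S(\psi)^\lambda$. We obtain
\begin{equation}\label{gain}
\mu(A^+)\ge\E\big[\mu(A^+|\chi_S)\,\Lambda^{\lambda-1}\big]\ge\mu(A)\,\E\big[1_{\mathcal G}\Lambda^\lambda\big].
\end{equation}

On $A$ we have $\bar\phi_B>\eps k$. Lemma \ref{super} with $\lambda=0$ and $f=q\,1_{\{\bar\phi_B>\eps k\}}$, followed by \eqref{env}, gives
\[
\E[1/\Lambda]\le\mu(\bar\phi_B>\eps k)\le e^{-ck}.
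\]
So $\Lambda\ge e^{ck}/10$ with probability at least $0.9$. Now \eqref{gain} yields $\mu(A^+)\ge0.07\,e^{cs/C_2}\mu(A)$.

\emph{The case $i=I$.} By \eqref{incr} and Lemma \ref{A}, $\mu(A)\le C4^{-0.8k_*}\le e^{-n/2}$. Since $\mu(A)>e^{-10n}$, \eqref{crude} gives $t+s\le10C_1n$. The set $\mathcal K=\{e_j(B)\le\theta_j\text{ for all }j<I\}$ is convex and contains $A$. Put $A'=\mathcal K\cap\{\max|\phi|\le C_1n\}$. By \eqref{env} and \eqref{crude}, $\mu(A')\ge1/2$, because $k_0$ is large. With $\lambda=s/(11C_1n)$,
\[
(1-\lambda)A+\lambda A'\subset\mathcal K\cap\{M_B>t\}\subset A^+.
\]
Hence \eqref{BM} gives $\mu(A^+)\ge\frac12\mu(A)^{1-\lambda}\ge\frac12e^{s/(22C_1)}\mu(A)$.
\end{proof}

\end{document}
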